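\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\Ca}{Cap}

\begin{document}
\title{\textbf{Isoperimetric Inequalities for Riesz Capacities and Higher Powers of the Laplacian}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in dimension $n\ge5$ the ball has the least Riesz capacity among compact sets of given volume for every kernel $|x|^{-\lambda}$ with $0<\lambda<n-2$. This completes the answer to a question of Mattila in these dimensions, and gives by duality the sharp weak-type fractional Sobolev inequality. We also treat $\lambda\ge1$ in dimension four and the limit case of logarithmic capacity in all dimensions, so that only $n=3,4$ with $0<\lambda<1$ remains open. For $\lambda\le n-4$ we add a quadratic remainder term. The same method proves the Faber-Krahn inequality for $(-\Delta)^k$, $k\ge3$, when $n\ge2k+1$.
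\end{abstract}

\section{Introduction}
In this paper we study whether the ball minimizes Riesz capacity at fixed volume when the kernel is less singular than the Newtonian one, a question going back to Mattila \cite{Mat}. We also study the companion question for the first eigenvalue of polyharmonic operators.

Let $\Ca_\lambda$ be the capacity associated with the kernel $|x|^{-\lambda}$ on $\R^n$, or with $-\log|x|$ if $\lambda=0$. The expected inequality, for a compact set $K$ and a ball $B$ of equal volume, is
\begin{equation}\label{iso}
\Ca_\lambda(K)\ge\Ca_\lambda(B).
\end{equation}
For $\lambda=n-2$ this is the classical isocapacitary inequality, see P\'olya and Szeg\H{o} \cite{PS}. Its sharp remainder term was found by De Philippis, Marini and Mukoseeva \cite{DMM}. For $n-2<\lambda<n$, (\ref{iso}) was proved by Watanabe \cite{Wat}, and again by Betsakos \cite{Bet} and M\'endez-Hern\'andez \cite{Men}. If we write $\lambda=n-2s$, capacity is obtained by minimizing the $\dot H^s$ norm, and these results cover exactly the orders $s\le1$, for which rearrangement decreases that norm. The range $\lambda<n-2$ is among the open problems on capacity ratios collected by Clark and Laugesen \cite{CL1}, and we know of no earlier proof for any exponent $0\le\lambda<n-2$. The same obstacle appears in the Faber-Krahn problem for $(-\Delta)^k$. For $k=2$ it was overcome by Nadirashvili \cite{Nad} and Ashbaugh and Benguria \cite{AB} in dimensions two and three, and recently by Suragan \cite{Sur} and Dai, Sun and Zhang \cite{DSZ} in dimensions four and five. We consider $k\ge3$, where we know of no result in any dimension $n\ge2$.

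Our method shares some features with the work of Liu and Zhang \cite{LZ} on remainder terms on the Heisenberg group, which builds on Chen, Frank and Weth \cite{CFW}. They move the problem to a sphere and use its conformal group, diagonalize the second variation by spherical harmonics so that its sign becomes an inequality between Gamma quotients, and reach a global statement by recovering compactness. They also pass between the Sobolev norm and its dual by completing a square. Our problems are not conformally invariant, but we let the conformal group of $\Sp^{n-1}$ act on all spheres about a point simultaneously. On average this action preserves the volume of every set, and we show that it strictly lowers the $\dot H^s$ norm of every non-radial function when $1<s\le\frac{n-1}2$. Hence extremizers are radial, which gives (\ref{iso}) for $\lambda\ge1$ and the Faber-Krahn inequality. Summing second variations over first spherical harmonics at an unknown, centered extremizer is a device of Frank and Lieb \cite{FL}. It was used for the perimeter in rank-one symmetric spaces by Kalaj \cite{Kal}, who centers at a geometric median, as we do. For $\lambda\le n-4$ we work on the dual side, with the Newtonian equilibrium measure as a trial measure; moments of that measure were compared with those of the ball in \cite{CL2}. The two ranges meet when $n\ge5$.

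\section{Isocapacitary, Weak Sobolev and Faber-Krahn Inequalities}
Throughout, $n\ge3$, $B_1$ is the unit ball, $\omega=|B_1|$, and $\sigma$ is the normalized surface measure on $\Sp^{n-1}$. Functions on $\R^n$ are real-valued, $|\cdot|_q$ is the $L^q$ norm, and balls are closed when we take their capacity.

\emph{Riesz Capacity.} Put $k_\lambda(x)=|x|^{-\lambda}$ for $0<\lambda<n$ and $k_0(x)=-\log|x|$. For a compactly supported probability measure $\mu$ and a compact set $K$, define
\[U_\lambda^\mu=k_\lambda*\mu,\qquad I_\lambda(\mu)=\int U_\lambda^\mu\,d\mu,\qquad W_\lambda(K)=\inf_{\operatorname{supp}\mu\subset K}I_\lambda(\mu).\]
The capacities $\Ca_\lambda=W_\lambda^{-1/\lambda}$ and $\Ca_0=e^{-W_0}$ scale like a length. A set has capacity zero if it carries no probability measure of finite energy. We use the following standard facts \cite{Lan,BHS}. If $W_\lambda(K)<\infty$, the infimum is attained by the \emph{equilibrium measure} $\mu$, and $U_\lambda^\mu\ge W_\lambda(K)$ a.e.\ on $K$. For $\lambda=n-2$ we also have $U^\mu_{n-2}\le W_{n-2}(K)$ everywhere. For $0\le\lambda\le n-2$ the equilibrium measure of $B_1$ is $\sigma$, and
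\[I_\lambda(\sigma)=\frac{2^{n-2-\lambda}\,\Gamma(\frac n2)\Gamma(\frac{n-1-\lambda}2)}{\sqrt\pi\,\Gamma(n-1-\frac\lambda2)}\qquad(\lambda>0).\]
For $\lambda<n-2$ the potential $U_\lambda^\sigma$ is radial and strictly superharmonic, hence strictly decreasing in $|x|$.

\begin{thm}\label{t-iso}\emph{(Isocapacitary inequality)}
Let $n\ge5$ and $0<\lambda<n-2$, or $n=4$ and $1\le\lambda<2$. If $K\subset\R^n$ is compact and $B$ is a ball with $|B|=|K|>0$, then
\[\Ca_\lambda(K)\ge\Ca_\lambda(B).\]
Equality holds if and only if $K$ is the union of a ball and a set of $\lambda$-capacity zero.
\end{thm}

\emph{Weak Sobolev Inequality.} Let $0<s<\frac n2$, $\lambda=n-2s$ and $q=\frac{2n}{\lambda}$. The space $\dot H^s\subset L^q$ is the completion of $C_c^\infty(\R^n)$ under $\norm u_s=|(-\Delta)^{s/2}u|_2$, and we put $\norm u_s=\infty$ for $u\in L^q\setminus\dot H^s$. The operator $(-\Delta)^{-s}$ has kernel $\gamma k_\lambda$, where $\gamma=\Gamma(\frac\lambda2)/(4^s\pi^{n/2}\Gamma(s))$. Expanding the square $|(-\Delta)^{s/2}u-c(-\Delta)^{-s/2}\mu|_2^2$ and optimizing in $c$, we have
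\begin{equation}\label{dual}
\Big(\int u\,d\mu\Big)^2\le\gamma I_\lambda(\mu)\norm u_s^2,\qquad \norm{U_\lambda^\mu}_s^2=\gamma^{-1}I_\lambda(\mu).
\end{equation}
Here $u\in\dot H^s$ is either continuous near $\operatorname{supp}\mu$, or the pointwise defined potential $(-\Delta)^{-s/2}f$ of some $0\le f\in L^2$. Theorem \ref{t-iso} has the following dual form.

\begin{thm}\label{t-weak}\emph{(Sharp weak Sobolev inequality)}
Let $n\ge5$ and $1<s<\frac n2$, or $n=4$ and $1<s\le\frac32$. Then for all $u\in\dot H^s$ and $t>0$,
\begin{equation}\label{weak}
\norm u_s^2\ge\frac{t^2}{\gamma I_\lambda(\sigma)}\left(\frac{|\{|u|\ge t\}|}{\omega}\right)^{2/q},
\end{equation}
with equality for $u=U_\lambda^\sigma$ and $t=I_\lambda(\sigma)$.
\end{thm}

\emph{Relation with Newtonian Capacity.} For small $\lambda$ the volume can be replaced by the Newtonian capacity. This yields a remainder term involving the Fraenkel asymmetry $\mathcal A(K)$, the minimum of $|K\triangle B|/|K|$ over balls with $|B|=|K|$.

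\begin{thm}\label{t-newton}\emph{(Comparison and stability)}
Let $0<\lambda\le n-4$. Then every compact $K\subset\R^n$ satisfies
\begin{equation}\label{ratio}
\frac{\Ca_\lambda(K)}{\Ca_\lambda(B_1)}\ge\frac{\Ca_{n-2}(K)}{\Ca_{n-2}(B_1)}.
\end{equation}
Moreover, there is $\alpha>0$ depending only on $n$ such that, if $|B|=|K|>0$,
\begin{equation}\label{stab}
\Ca_\lambda(K)\ge\Ca_\lambda(B)\big(1+\alpha\,\mathcal A(K)^2\big).
\end{equation}
\end{thm}

The power $2$ cannot be lowered. Indeed, let $A=\operatorname{diag}(e^\epsilon,e^{-\epsilon},1,\dots,1)$. By Plancherel's theorem, composing the radial function $U^\sigma_\lambda$ with $A^{-1}$ changes its $\dot H^s$ norm by $O(\epsilon^2)$. So (\ref{dual}) gives $\Ca_\lambda(AB_1)\le\Ca_\lambda(B_1)+O(\epsilon^2)$, while $\mathcal A(AB_1)$ is of order $|\epsilon|$.

\emph{Faber-Krahn Inequality.} For an integer $k$ and a nonempty open set $\Omega$ of finite volume, the first Dirichlet eigenvalue of $(-\Delta)^k$ is
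\[\Lambda_k(\Omega)=\min\{\norm u_k^2:\ u\in H_0^k(\Omega),\ |u|_2=1\}.\]

\begin{thm}\label{t-fk}\emph{(Polyharmonic Faber-Krahn inequality)}
Let $k\ge3$ and $n\ge2k+1$, and let $B$ be an open ball with $|B|=|\Omega|$. Then $\Lambda_k(\Omega)\ge\Lambda_k(B)$. If equality holds, $\Omega$ is a ball up to a null set.
\end{thm}

No regularity of $\Omega$ and no sign condition on the eigenfunction is assumed. We do not settle the case $n\le2k$.

\section{Limit Case --- Logarithmic Capacity}
At the endpoint $\lambda=0$, or $s=\frac n2$, no restriction on the dimension is needed. The planar case is classical \cite{PS}.

\begin{thm}\label{t-log}\emph{(Isocapacitary inequality for the logarithmic kernel)}
Let $n\ge3$, let $K\subset\R^n$ be compact and let $B$ be a ball with $|B|=|K|>0$.
\begin{enumerate}
\item[$1)$] $\Ca_0(K)\ge\Ca_0(B)$, with equality if and only if $K$ is the union of a ball and a set of logarithmic capacity zero.
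\item[$2)$] If $n\ge4$, then \emph{(\ref{ratio})} and \emph{(\ref{stab})} hold for $\lambda=0$.
\end{enumerate}
\end{thm}

For $n\ge5$ this follows by differentiation in $\lambda$. Dimension four needs a renormalization, and dimension three uses an Onofri-type inequality on $\Sp^2$. Together with the earlier results, Theorems \ref{t-iso} and \ref{t-log} establish (\ref{iso}) for all $n\ge2$ and $0\le\lambda<n$, except for $n\in\{3,4\}$ with $0<\lambda<1$. Our arguments do not reach those cases.

\section{Proof of Main Results}
By scaling we may assume $|K|=\omega$. For the equality statements in Theorems \ref{t-iso} and \ref{t-log}, it suffices to show that equality forces $K$ to be a ball up to a null set. Indeed, $K$ is closed, so after a translation it then contains $B_1$. If $K\setminus B_1$ carried a probability measure $\mu$ of finite energy, the derivative of $I_\lambda((1-\epsilon)\sigma+\epsilon\mu)$ at $\epsilon=0$ would be $2(\int U_\lambda^\sigma d\mu-I_\lambda(\sigma))<0$, contradicting equality. Conversely, adding a set of capacity zero does not change $W_\lambda$.

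\subsection{Proof of the Isocapacitary Inequality for $\lambda\ge1$}
In this subsection $1<s\le\frac{n-1}2$, that is, $1\le\lambda<n-2$. Put $\nu=\frac n2-1$ and
\[F_s(a)=F_s(a,\tau)=4^s\left|\frac{\Gamma(\frac{a+1+s+i\tau}2)}{\Gamma(\frac{a+1-s+i\tau}2)}\right|^2,\qquad\tau\in\R.\]
For $w$ in the dense subspace $\mathcal D=C_c^\infty(\R^n\setminus\{0\})$ of $\dot H^s$, let
\[\widetilde w(\tau,\theta)=(2\pi)^{-1/2}\int_0^\infty r^{\frac n2-s-i\tau}w(r\theta)\frac{dr}r,\]
and let $\widetilde w_l(\tau)$ be its component in the space $\mathcal H_l$ of spherical harmonics of degree $l$. Then
\begin{equation}\label{mellin}
\norm w_s^2=\sum_{l\ge0}\int_\R F_s(l+\nu,\tau)\,|\widetilde w_l(\tau)|_2^2\,d\tau,\qquad
\int\frac{w^2}{|x|^{2s}}\,dx=\sum_{l\ge0}\int_\R|\widetilde w_l(\tau)|_2^2\,d\tau,
\end{equation}
with norms taken for the unnormalized surface measure. This is the known diagonalization behind the Hardy-Rellich embedding $\dot H^s\subset L^2(|x|^{-2s}dx)$, see \cite{Yaf}. From $\Gamma(z+1)=z\Gamma(z)$ we get
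\begin{equation}\label{rec}
F_s(a\pm1)=F_{s-1}(a)\big((a\pm s)^2+\tau^2\big).
\end{equation}

\begin{lem}\label{gamma}\emph{(An inequality for Gamma quotients)}
For $a\ge s>1$ and $\tau\in\R$,
\[Q(a):=\frac{F_s(a)}{F_{s-1}(a)}>p(a):=a^2+\tau^2-s(s-1).\]
\end{lem}
\begin{proof}
By (\ref{rec}) and direct expansion,
\[Q(a)Q(a+1)=\big((a+s)^2+\tau^2\big)\big((a+1-s)^2+\tau^2\big)=p(a)p(a+1)+s(s-1)(4\tau^2+1).\]
On $[s,\infty)$ the function $p$ is positive and increasing. Hence, with $\beta=Q/p$, the product $\beta(a)\beta(a+1)$ is strictly decreasing, and so $\beta(a)>\beta(a+2)>\beta(a+4)>\cdots$. By Stirling's formula $\beta$ tends to $1$ at infinity. Therefore $\beta(a)>1$.
\end{proof}

For $b\in\R^n$ let $\phi_b$ be the time-one flow of the conformal vector field $X_b=b-(b\cdot\theta)\theta$ on $\Sp^{n-1}$, and define
\[T_bu(r\theta)=u(r\phi_b(\theta)).\]
The following local estimate is the main step.

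\begin{pro}\label{local}\emph{(Averaged second variation)}
Let $1<s\le\frac{n-1}2$ and suppose $u\in\dot H^s$ is not radial about the origin. Then there is $c>0$ such that, for all small $t>0$,
\[\int_{\Sp^{n-1}}\norm{T_{te}u}_s^2\,d\sigma(e)\le\norm u_s^2-ct^2.\]
\end{pro}
\begin{proof}
First take $w\in\mathcal D$. The fields $X_j=X_{e_j}$ satisfy $\sum_jX_j^2=\Delta_{\Sp}$ and $\sum_j\theta_jX_j=0$. Thus
\[L(w):=\sum_{j=1}^n\frac{d^2}{dt^2}\Big|_{t=0}\norm{T_{te_j}w}_s^2=2\sum_j\norm{X_jw}_s^2+2\langle\Delta_{\Sp}w,w\rangle_s.\]
The $X_j$ act only on $\theta$. For each $\tau$, (\ref{mellin}) therefore gives a rotation-invariant form in $\widetilde w(\tau,\cdot)$, which is diagonal with respect to the $\mathcal H_l$ and scalar on each, by Schur's lemma. It vanishes on $\mathcal H_0$.

Let $l\ge1$, $a=l+\nu$, and $Y\in\mathcal H_l$ with $|Y|_2=1$, so that $\Delta_\Sp Y=-(a^2-\nu^2)Y$. Write $\theta_jY=Y_j^++Y_j^-$ with $Y_j^\pm\in\mathcal H_{l\pm1}$. The identity $2X_jY=\Delta_\Sp(\theta_jY)-\theta_j\Delta_\Sp Y+(n-1)\theta_jY$ gives
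\[X_jY=-(a-\nu)Y_j^++(a+\nu)Y_j^-.\]
Put $m_\pm=\sum_j|Y_j^\pm|_2^2$. From $\sum\theta_j^2=1$ and $\sum\theta_jX_j=0$ we get $m_++m_-=1$ and $(a-\nu)m_+=(a+\nu)m_-$, so $m_\pm=\frac{a\pm\nu}{2a}$. Hence $L(w)=-\sum_{l\ge1}\int d_l(\tau)|\widetilde w_l(\tau)|_2^2d\tau$, where
\begin{align*}
d_l(\tau)&=\frac{a^2-\nu^2}{a}\Big(2aF_s(a)-(a-\nu)F_s(a+1)-(a+\nu)F_s(a-1)\Big)\\
&=2(a^2-\nu^2)F_{s-1}(a)\Big(Q(a)-p(a)+s(n-1-2s)\Big).
\end{align*}
The second line uses (\ref{rec}). Since $a\ge\frac n2>s$ and $2s\le n-1$, Lemma \ref{gamma} gives $d_l(\tau)>0$. Define
\[N(w)=\sum_{l\ge1}\int_\R\min\{1,d_l(\tau)\}\,|\widetilde w_l(\tau)|_2^2\,d\tau.\]
This form is continuous on $L^2(|x|^{-2s}dx)$ and vanishes only on radial functions, and $L\le-N$ on $\mathcal D$.

Since $u$ need not be smooth, we integrate this inequality before passing to the limit. Let $G=SO_0(n,1)$ act conformally on $\Sp^{n-1}$, and put $w_g(r\theta)=w(r\,g\theta)\in\mathcal D$. The smooth function $h(g)=\norm{w_g}_s^2$ is right invariant under $SO(n)$, so it is a function on the hyperbolic space $G/SO(n)$. The curves $t\mapsto g\phi_{te_j}$ project to orthogonal unit speed geodesics. Hence the hyperbolic Laplacian satisfies
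\[\Delta h(g)=L(w_g)\le-N(w_g).\]
Let $m(r)$ be the mean of $h$ over the geodesic sphere $\{\phi_{re}:|e|=1\}$, and let $\delta=\inf_{|b|\le t}N(T_bw)$. Then $(m'\sinh^{n-1}r)'\le-\delta\sinh^{n-1}r$ for $r\le t$. Integrating twice, we obtain for $0<t\le1$ and some $c_n>0$
\begin{equation}\label{mean}
\int\norm{T_{te}w}_s^2\,d\sigma(e)\le\norm w_s^2-c_nt^2\inf_{|b|\le t}N(T_bw).
\end{equation}

The operators $T_b$, $|b|\le1$, are uniformly bounded on $L^q$ and on $L^2(|x|^{-2s}dx)$, and $\norm\cdot_s$ is lower semicontinuous on $L^q$. By density and Fatou's lemma, (\ref{mean}) holds for $u$. Finally, $T_bu\to u$ in $L^2(|x|^{-2s}dx)$ as $b\to0$, so the infimum in (\ref{mean}) tends to $N(u)>0$.
\end{proof}

Next we see how $T_b$ changes integrals. For $|e|=1$ the Jacobian of $\phi_{te}^{-1}$ is
\[J_{te}(\theta)=(\cosh t-e\cdot\theta\sinh t)^{1-n}=1+(n-1)t\,e\cdot\theta+O(t^2).\]
It has mean $1$ in $\theta$, and hence in $e$ by symmetry. So for $\psi\in L^1(\R^n)$, uniformly in $e$,
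\begin{equation}\label{jac}
\int T_{te}\psi=\int\psi+(n-1)t\,e\cdot\!\int\psi\,\frac x{|x|}\,dx+O(t^2),\qquad\int\Big(\int T_{te}\psi\Big)d\sigma(e)=\int\psi.
\end{equation}
Call a set $A$ with $0<|A|<\infty$ \emph{centered} if $\int_A\frac{x}{|x|}dx=0$. Every such set has a centered translate: move to the origin a minimum point of the coercive $C^1$ function $y\mapsto\int_A(|x-y|-|x|)dx$.

To obtain a global statement we need an extremizer for
\[S=\inf\{\norm u_s^2:\ |\{u\ge1\}|\ge\omega\}.\]
Sobolev's inequality and the trial function $U_\lambda^\sigma/I_\lambda(\sigma)$ give $0<S\le(\gamma I_\lambda(\sigma))^{-1}$. By scaling,
\begin{equation}\label{scale}
\norm w_s^2\ge S\,t^2\big(|\{w\ge t\}|/\omega\big)^{2/q},\qquad w\in\dot H^s,\ t>0.
\end{equation}

\begin{lem}\label{compact}\emph{(Recovery of compactness)}
The infimum $S$ is attained.
\end{lem}
\begin{proof}
We begin with a form of Lieb's translation lemma \cite{Lieb}. Suppose that $(u_j)$ is bounded in $\dot H^s$ and $\norm{u_j}_{L^2(A_j)}\ge c>0$ for some sets with $|A_j|\le\omega$. Let $u_j^<$ be the part of $u_j$ with frequencies $|\xi|\le R$. For large fixed $R$ we have $|u_j-u_j^<|_2\le R^{-s}\norm{u_j}_s\le c/2$, so $|u_j^<(x_j)|\ge c/(2\sqrt\omega)$ at some point $x_j$. The functional $u\mapsto u^<(0)$ is bounded on $\dot H^s$, because $2s<n$. After translating and passing to a subsequence, $u_j$ thus converges weakly to some $u\ne0$, and also a.e.\ by Rellich's theorem.

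Apply this to a minimizing sequence, with $A_j\subset\{u_j\ge1\}$ of measure $\omega$, and write $|\{u\ge1\}|=m\omega$. If $m\ge1$, then $u$ is a minimizer. Suppose $m<1$. For $0<\epsilon<1$,
\[\{u_j\ge1\}\subset\{u_j-u\ge1-\epsilon\}\cup\big(\{u_j\ge1\}\cap\{u>\epsilon\}\big).\]
As $\{u>\epsilon\}$ has finite measure, the measure of the last intersection has upper limit at most $m\omega$. Now use $\norm{u_j}_s^2=\norm u_s^2+\norm{u_j-u}_s^2+o(1)$ and (\ref{scale}), and let $\epsilon\to0$. This gives
\[S\ge\norm u_s^2+S(1-m)^{2/q}\ge S\big(m^{2/q}+(1-m)^{2/q}\big).\]
Since $2/q<1$, we must have $m=0$, and then $u=0$, a contradiction.
\end{proof}

\emph{Proof of Theorem \ref{t-iso} for $\lambda\ge1$.}
Let $u$ be any minimizer for $S$. By (\ref{scale}), $A=\{u\ge1\}$ has measure $\omega$, and we translate so that $A$ is centered. By (\ref{jac}) with $\psi=\mathbf 1_A$, the quantity $V(te)=|\{T_{te}u\ge1\}|/\omega$ equals $1+O(t^2)$ and has mean $1$ in $e$. Therefore
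\[\int\norm{T_{te}u}_s^2\,d\sigma(e)\ge S\int V(te)^{2/q}d\sigma(e)=\norm u_s^2+O(t^4).\]
By Proposition \ref{local}, $u$ is radial. Since $u\in H^1_{loc}$, it is then continuous away from the origin. If $u\ge1$ on the sphere $|x|=R$, then (\ref{dual}) for the uniform measure on this sphere gives
\[R^\lambda\le\gamma I_\lambda(\sigma)S\le1.\]
So $A\subset B_1$, and hence $A=B_1$ up to a null set. Letting $R\to1$, we get $S=(\gamma I_\lambda(\sigma))^{-1}$.

Now let $|K|=\omega$ and let $\mu$ be the equilibrium measure of $K$. The function $u=U_\lambda^\mu/W_\lambda(K)$ is at least $1$ a.e.\ on $K$, so
\[(\gamma W_\lambda(K))^{-1}=\norm u_s^2\ge S=(\gamma W_\lambda(B_1))^{-1}.\]
This is (\ref{iso}). In case of equality $u$ is a minimizer. Then, up to null sets, $K$ lies in the unit ball $\{u\ge1\}$ and so coincides with it. \qed

\subsection{Proof of the Comparison and the Weak Sobolev Inequality}
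Let $v^*$ denote the symmetric decreasing rearrangement of $v$. The following consequence of the Newtonian isocapacitary inequality is classical in substance, cf.\ \cite{PS}.

\begin{lem}\label{levels}\emph{(Level sets of the Newtonian potential)}
Suppose $W_{n-2}(K)=1$. Let $\mu$ be the Newtonian equilibrium measure of $K$ and $v=U^\mu_{n-2}$. Then $v^*\le v_0:=U_{n-2}^\sigma=\min\{1,|x|^{2-n}\}$.
\end{lem}
\begin{proof}
We have $v\le1$. Let $0<t<1$, let $K'\subset\{v>t\}$ be compact with $|K'|>0$, and let $\mu'$ be its Newtonian equilibrium measure. By (\ref{iso}) for $\lambda=n-2$,
\[t\le\int v\,d\mu'=\int U^{\mu'}_{n-2}\,d\mu\le W_{n-2}(K')\le(\omega/|K'|)^{\frac{n-2}n}.\]
Hence $|\{v>t\}|\le\omega t^{-n/(n-2)}=|\{v_0>t\}|$.
\end{proof}

\emph{Proof of Theorem \ref{t-newton}.}
For (\ref{ratio}) we may assume $\Ca_{n-2}(K)>0$, and we scale so that $W_{n-2}(K)=1=W_{n-2}(B_1)$. Take $\mu$ and $v$ as in Lemma \ref{levels}. If $0<\lambda<n-4$, the composition formula for Riesz kernels reads $k_\lambda=c\,k_{n-2}*k_{\lambda+4}*k_{n-2}$ with $c>0$. By Tonelli's theorem, Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} and Lemma \ref{levels},
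\begin{equation}\label{energy}
I_\lambda(\mu)=c\iint\frac{v(x)v(y)}{|x-y|^{\lambda+4}}\le c\iint\frac{v^*(x)v^*(y)}{|x-y|^{\lambda+4}}\le c\iint\frac{v_0(x)v_0(y)}{|x-y|^{\lambda+4}}=I_\lambda(\sigma).
\end{equation}
If $\lambda=n-4>0$, then $k_\lambda=c\,k_{n-2}*k_{n-2}$, and $I_\lambda(\mu)=c|v|_2^2\le c|v_0|_2^2=I_\lambda(\sigma)$. In both cases $W_\lambda(K)\le I_\lambda(\mu)\le W_\lambda(B_1)$, which is (\ref{ratio}).

The theorem of \cite{DMM} states that the Newtonian capacity $1/W_{n-2}$ of an open set of volume $\omega$ exceeds that of $B_1$ by at least $c(n)\mathcal A^2$. It extends to compact sets by taking shrinking open neighborhoods, along which capacity, volume and asymmetry converge. So for $|K|=\omega$ the right side of (\ref{ratio}) is at least $(1+c(n)\mathcal A(K)^2)^{1/(n-2)}$. Since $\mathcal A\le2$, (\ref{stab}) follows. \qed

\medskip
\emph{End of the proof of Theorem \ref{t-iso}.}
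The remaining case is $n\ge5$ and $0<\lambda<1$. Then $\lambda\le n-4$, and (\ref{stab}) gives both the inequality and the equality case. \qed

\medskip
\emph{Proof of Theorem \ref{t-weak}.}
Write $u=(-\Delta)^{-s/2}f$ and put $\bar u=(-\Delta)^{-s/2}|f|$. Then $\bar u\ge|u|$ a.e.\ and $\norm{\bar u}_s=\norm u_s$. For compact $K\subset\{\bar u\ge t\}$ with $|K|>0$, (\ref{dual}) and Theorem \ref{t-iso} give
\[t^2\le\gamma W_\lambda(K)\norm u_s^2\le\gamma I_\lambda(\sigma)(\omega/|K|)^{2/q}\norm u_s^2.\]
Inner regularity gives (\ref{weak}). The equality statement follows from (\ref{dual}), since $\{U_\lambda^\sigma\ge I_\lambda(\sigma)\}=B_1$. \qed

\subsection{Proof of the Faber-Krahn Inequality}
We relax the problem to
\[\Lambda=\inf\{\norm u_k^2:\ u\in H^k(\R^n),\ |u|_2=1,\ |\{u\ne0\}|\le\omega\}.\]
Then $0<\Lambda\le\Lambda_k(\Omega)$ whenever $|\Omega|=\omega$. By scaling,
\begin{equation}\label{scale2}
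\norm w_k^2\ge\Lambda\big(|\{w\ne0\}|/\omega\big)^{-2k/n}|w|_2^2\qquad\text{if }0<|\{w\ne0\}|<\infty.
\end{equation}

\begin{pro}\label{radial}\emph{(Existence and symmetry of extremizers)}
The infimum $\Lambda$ is attained, and every minimizer is radial about some point.
\end{pro}
\begin{proof}
Let $(u_j)$ be a minimizing sequence. By the first paragraph of the proof of Lemma \ref{compact}, we may assume that $u_j\to u\ne0$ weakly in $H^k$ and a.e. Then $|\{u\ne0\}|\le\omega$ by Fatou's lemma. The form
\[E(f,g)=\int\nabla^kf\cdot\nabla^kg-\Lambda\int fg\]
is positive semidefinite on the space of $H^k$ functions vanishing a.e.\ on $\{u_j=0\}$, and $E(u_j,u_j)\to0$. By the Cauchy-Schwarz inequality, $E(u_j,\chi u_j)\to0$ for every $0\le\chi\in C_c^\infty$. Expand this by the Leibniz rule. The term $\int\chi|\nabla^ku_j|^2$ is weakly lower semicontinuous, and the others converge by Rellich's theorem. So $E(u,\chi u)\le0$. Dilating $\chi$ to the constant $1$ gives $E(u,u)\le0$, and $u/|u|_2$ is a minimizer.

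Let $u$ be any minimizer. By (\ref{scale2}), $\{u\ne0\}$ has measure $\omega$, and we may take it centered. By (\ref{jac}),
\[M(te)=|T_{te}u|_2^2=1+O(t),\qquad V(te)=|\{T_{te}u\ne0\}|/\omega=1+O(t^2),\]
and both have mean $1$ in $e$. As $MV^{-2k/n}=M-\frac{2k}n(V-1)+O(t^3)$, (\ref{scale2}) gives
\[\int\norm{T_{te}u}_k^2\,d\sigma(e)\ge\norm u_k^2+O(t^3).\]
Proposition \ref{local} with $s=k\le\frac{n-1}2$ shows that $u$ is radial.
\end{proof}

\emph{Proof of Theorem \ref{t-fk}.}
It remains to exclude annuli. For radial $u\in\dot H^k$ write $u(x)=g(z)$ with $z=r^2=|x|^2$, and put $y=z^{n/2}$ and $f(y)=2^kz^{k/2}g^{(k)}(z)$. We have
\[2^kz^k\partial_z^k=\prod_{j=0}^{k-1}(r\partial_r-2j),\qquad F_k(\nu,\tau)=\prod_{j=0}^{k-1}\Big|\frac n2-k+2j+i\tau\Big|^2.\]
So (\ref{mellin}) and density give
\begin{equation}\label{oned}
\norm u_k^2=\omega\int_0^\infty f^2\,dy,\qquad|u|_2^2=\omega\int_0^\infty g^2\,dy.
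\end{equation}

Let $u$ be a radial minimizer, so that $g\in H^k_{loc}(0,\infty)\subset C^{k-1}$. Let $O$ be the open set where $(g,g',\dots,g^{(k-1)})\ne0$. The zeros of $g$ in $O$ are isolated, and $g^{(k)}=0$ a.e.\ outside $O$. Hence $O$ has measure $1$ in the variable $y$, and both integrals in (\ref{oned}) split over its components. One component, say $a<y<a+\ell$ with $a\ge0$ and $\ell\le1$, therefore satisfies $\int f^2\le\Lambda\int g^2$. On it, Taylor's formula at the right endpoint gives
\[g(y^{2/n})=(-1)^k\int_y^{a+\ell}\mathcal K(y,y')f(y')\,dy',\qquad\mathcal K(y,y')=c_{n,k}\frac{(z'-z)^{k-1}}{(z')^{\nu+k/2}},\]
where $z=y^{2/n}$, $z'=(y')^{2/n}$ and $c_{n,k}>0$. Since $y^{2/n}$ is increasing and concave, $\mathcal K(y+a,y'+a)\le\mathcal K(y,y')$ for $y<y'$, strictly if $a>0$.

Put $f_0(y)=|f(y+a)|$ on $(0,\ell)$, and define
\[u_0(x)=\int_{|x|^n}^\ell\mathcal K(|x|^n,y')f_0(y')\,dy'\quad\text{on the ball }D=\{|x|^n<\ell\}.\]
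Then $u_0\in H_0^k(D)$ and $\norm{u_0}_k^2=\omega\int f_0^2$. Indeed, for $f_0\in C_c^\infty(0,\ell)$ the function $u_0$ is a polynomial in $|x|^2$ near the origin and lies in $C_c^\infty(D)$, so (\ref{oned}) applies; the general case follows by approximation in $L^2(0,\ell)$. The kernel inequality gives $|u_0|_2^2\ge\omega\int_a^{a+\ell}g^2dy$, strictly if $a>0$. Therefore
\[\Lambda\ge\frac{\norm{u_0}_k^2}{|u_0|_2^2}\ge\Lambda_k(D)=\ell^{-2k/n}\Lambda_k(B_1)\ge\Lambda_k(B_1)\ge\Lambda.\]
So $\Lambda=\Lambda_k(B_1)$, which proves the inequality. Moreover $a=0$ and $\ell=1$, so $\{u\neq0\}$ is a unit ball up to a null set for every minimizer $u$. If $|\Omega|=\omega$ and $\Lambda_k(\Omega)=\Lambda$, a first eigenfunction of $\Omega$ is a minimizer, and the equality statement follows. \qed

\subsection{Proof of the Limit Case}
In dimension three we use two known refinements of Onofri's inequality.

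\begin{lem}\label{onofri}\emph{(Chang-Gui \cite{CG}, Gui-Moradifam \cite{GM})}
Every $\varphi\in H^1(\Sp^2)$ satisfies
\[\frac23\int|\nabla\varphi|^2d\sigma+2\int\varphi\,d\sigma\ge\frac12\log\left(\Big(\int e^{2\varphi}d\sigma\Big)^2-\Big|\int e^{2\varphi}\theta\,d\sigma\Big|^2\right).\]
If $\int e^{2\varphi}\theta\,d\sigma=0$, the same holds with $\frac23$ replaced by $\frac12$.
\end{lem}

\emph{Proof of Theorem \ref{t-log}.}
First let $n\ge4$, and take $\mu$ and $v$ as in Lemma \ref{levels}. It suffices to prove $I_0(\mu)\le I_0(\sigma)$. Then (\ref{ratio}) and (\ref{stab}) follow as before, and they imply $1)$.

For $n\ge5$, subtract $1$ from both ends of (\ref{energy}), divide by $\lambda$ and let $\lambda\to0$. Dominated convergence applies because $\mu$ and $\sigma$ have compact support and finite Newtonian energy.

For $n=4$, Newton's theorem gives
\[\int_{|z-y|<R}\frac{dz}{|z-x|^2|z-y|^2}=2\pi^2\Big(\frac12+\log\frac R{|x-y|}\Big),\qquad R\ge|x-y|>0.\]
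For $x,y$ in a bounded set, replacing the domain by $\{|z|<R\}$ costs $O(1/R)$. Hence
\[\int_{|z|<R}v^2\,dz=2\pi^2\Big(\frac12+\log R+I_0(\mu)\Big)+O(1/R),\]
and likewise for $v_0$ and $\sigma$. By Lemma \ref{levels}, $\int_{|z|<R}v^2\le\int_{|z|<R}(v^*)^2\le\int_{|z|<R}v_0^2$. Letting $R\to\infty$ gives $I_0(\mu)\le I_0(\sigma)$.

Now let $n=3$, and let $K$ be centered with $|K|=\omega$. Put
\[R(\theta)=\max\{r\ge0:r\theta\in K\cup\{0\}\},\qquad h=\log R,\qquad V(\theta)=3\int_0^\infty\mathbf 1_K(r\theta)r^2dr.\]
Then $V\le e^{3h}$, $\int V\,d\sigma=1$ and $\int V\theta\,d\sigma=0$. The function $h$ is upper semicontinuous, bounded above, and finite on a set of positive measure. So the lower semicontinuous functional $I_0(\rho)-\int h\,d\rho$ attains a finite minimum $m$ at some probability measure $\rho$ on $\Sp^2$. The image $\mu$ of $\rho$ under $\theta\mapsto R(\theta)\theta$ is carried by $K$. Since $|r\theta-r'\eta|^2\ge rr'|\theta-\eta|^2$,
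\begin{equation}\label{ray}
W_0(K)\le I_0(\mu)\le I_0(\rho)-\int h\,d\rho=m.
\end{equation}
Varying $\rho$ towards measures with bounded density on sets where $h$ is bounded, we find
\[f:=2U_0^\rho-2I_0(\rho)+\int h\,d\rho\ \ge\ h\qquad\sigma\text{-a.e.}\]
On $L^2(\sigma)$ the kernel $-\log|\theta-\eta|$ has eigenvalue $I_0(\sigma)$ on $\mathcal H_0$ and $\frac1{2l(l+1)}$ on $\mathcal H_l$, $l\ge1$. Thus $f\in H^1(\Sp^2)$, $\int|\nabla f|^2d\sigma=2(I_0(\rho)-I_0(\sigma))$ and $\int U_0^\rho d\sigma=I_0(\sigma)$. By Lemma \ref{onofri} with $\varphi=\frac32f$, and because $e^{3f}\ge V$ and $1-\theta\cdot\eta\ge0$,
\begin{align*}
I_0(\sigma)-m=\int f\,d\sigma+\frac12\int|\nabla f|^2d\sigma
&\ge\frac16\log\iint e^{3f(\theta)}e^{3f(\eta)}(1-\theta\cdot\eta)\,d\sigma\,d\sigma\\
&\ge\frac16\log\iint V(\theta)V(\eta)(1-\theta\cdot\eta)\,d\sigma\,d\sigma=0.
\end{align*}
With (\ref{ray}) this gives $W_0(K)\le I_0(\sigma)=W_0(B_1)$.

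If equality holds, then $e^{3f}=V$ a.e., so $\int e^{3f}\theta\,d\sigma=0$. The second part of Lemma \ref{onofri} now gives $0=I_0(\sigma)-m\ge\frac18\int|\nabla f|^2d\sigma$. Hence $f=0$ and $V=R^3=1$ a.e., so $K$ is the unit ball up to a null set. \qed

\begin{thebibliography}{DMM21}
\bibitem[AB95]{AB} M. S. Ashbaugh and R. D. Benguria, On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions, \emph{Duke Math. J.} 78 (1995).
\bibitem[Bet04]{Bet} D. Betsakos, Symmetrization, symmetric stable processes, and Riesz capacities, \emph{Trans. Amer. Math. Soc.} 356 (2004).
\bibitem[BHS19]{BHS} S. V. Borodachov, D. P. Hardin and E. B. Saff, \emph{Discrete Energy on Rectifiable Sets}, Springer, 2019.
\bibitem[CFW13]{CFW} S. Chen, R. L. Frank and T. Weth, Remainder terms in the fractional Sobolev inequality, \emph{Indiana Univ. Math. J.} 62 (2013).
\bibitem[CG23]{CG} S.-Y. A. Chang and C. Gui, A sharp inequality on the exponentiation of functions on the sphere, \emph{Comm. Pure Appl. Math.} 76 (2023).
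\bibitem[CLa]{CL1} C. Clark and R. S. Laugesen, Maximizing Riesz capacity ratios: conjectures and theorems, arXiv preprint.
\bibitem[CLb]{CL2} C. Clark and R. S. Laugesen, Balls minimize moments of logarithmic and Newtonian equilibrium measures, arXiv preprint.
\bibitem[DMM21]{DMM} G. De Philippis, M. Marini and E. Mukoseeva, The sharp quantitative isocapacitary inequality, \emph{Rev. Mat. Iberoam.} 37 (2021).
\bibitem[DSZ26]{DSZ} G. Dai, Y. Sun and Y. Zhang, Rayleigh's conjecture for clamped plates in dimensions four and five, arXiv:2611.29957.
\bibitem[FL12]{FL} R. L. Frank and E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, \emph{Ann. of Math.} 176 (2012).
\bibitem[GM18]{GM} C. Gui and A. Moradifam, The sphere covering inequality and its applications, \emph{Invent. Math.} 214 (2018).
\bibitem[Kal26]{Kal} D. Kalaj, The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type, arXiv:2607.20055.
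\bibitem[Lan72]{Lan} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.
\bibitem[Lie83]{Lieb} E. H. Lieb, On the lowest eigenvalue of the Laplacian for the intersection of two domains, \emph{Invent. Math.} 74 (1983).
\bibitem[LL01]{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.
\bibitem[LZ15]{LZ} H. Liu and A. Zhang, Remainder terms for several inequalities on some groups of Heisenberg-type, \emph{Sci. China Math.} 58 (2015).
\bibitem[Mat90]{Mat} P. Mattila, Orthogonal projections, Riesz capacities, and Minkowski content, \emph{Indiana Univ. Math. J.} 39 (1990).
\bibitem[MH06]{Men} P. J. M\'endez-Hern\'andez, An isoperimetric inequality for Riesz capacities, \emph{Rocky Mountain J. Math.} 36 (2006).
\bibitem[Nad95]{Nad} N. S. Nadirashvili, Rayleigh's conjecture on the principal frequency of the clamped plate, \emph{Arch. Rational Mech. Anal.} 129 (1995).
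\bibitem[PS51]{PS} G. P\'olya and G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton Univ. Press, 1951.
\bibitem[Sur26]{Sur} D. Suragan, Rayleigh's conjecture in dimensions four and five, arXiv:2611.11250.
\bibitem[Wat83]{Wat} T. Watanabe, The isoperimetric inequality for isotropic unimodal L\'evy processes, \emph{Z. Wahrsch. Verw. Gebiete} 63 (1983).
\bibitem[Yaf99]{Yaf} D. Yafaev, Sharp constants in the Hardy-Rellich inequalities, \emph{J. Funct. Anal.} 168 (1999).
\end{thebibliography}

\end{document}
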